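\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\F{\mathcal{F}}\def\A{\mathcal{A}}
\def\vol{\operatorname{vol}}\def\conv{\operatorname{conv}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\title{Mixed-integer centerpoints: Optimal oracle complexity\\ and a counterexample to Oertel's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a cutting plane algorithm for convex minimization over $\Z^n\times\R^d$ whose number of oracle calls matches the lower bounds of Basu and Oertel, up to an absolute constant factor and an additive term that depends only on $n$ and $d$. Such a bound was expected to come from Oertel's conjecture that every convex body has a mixed-integer point of halfspace depth at least $1/(e2^n)$. We show that this conjecture is false. We also show that it is true up to a factor $O(n)$, whatever the number of continuous variables.
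\end{abstract}

\section{Introduction}\label{sec:intro}

Let $n\ge1$, $d\ge0$ and $S=\Z^n\times\R^d$. We study the problem
\begin{equation}\label{eq:problem}
\min_{(x,y)\in S} g(x,y),
\end{equation}
where the convex function $g$ is known only through an oracle that reports a value and a subgradient. The question is how many oracle calls are needed. Without integer variables, the method of centers of gravity~\cite{Levin,Newman} is optimal up to a constant factor~\cite{NY}. With integer variables, the best known upper bounds are those of Oertel~\cite{Oertel} and Basu and Oertel~\cite{BO}. They exceed the best lower bounds~\cite{BO,Basu,BJKM} by a factor linear in the dimension.

\subsection*{Centerpoints}

For $K\subseteq\R^{n+d}$ and $x\in\R^n$, let $K_x:=\{y:(x,y)\in K\}$ be the fiber over $x$. The {\em mixed-integer volume} of $K$ is
$$\nu(K):=\sum_{z\in\Z^n}\vol_d(K_z),$$
which for $d=0$ counts lattice points. A bounded convex set $K$ with $\nu(K)>0$ defines the probability measure $\mu_K(\cdot):=\nu(K\cap\cdot)/\nu(K)$. Its {\em centerpoints} are the points that attain
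$$\F(S,\mu_K):=\max_{p\in S}\;\inf_{H\ni p}\mu_K(H),$$
where $H$ ranges over closed halfspaces. The algorithm of~\cite{BO} always queries a centerpoint of the remaining search region. Its analysis rests on the Helly-type bound
\begin{equation}\label{eq:helly}
\F(S,\mu_K)\ge\frac{1}{2^n(d+1)}.
\end{equation}
Oertel~\cite[Conjecture 4.1.20]{Oertel}, see also~\cite{BO}, conjectured that for every convex body
\begin{equation}\label{eq:conj}
\F(S,\mu_K)\ge\frac1{2^n}\Big(\frac{d}{d+1}\Big)^d\ge\frac{1}{e\,2^n}.
\end{equation}
This conjecture has been the proposed route to closing the gap in oracle complexity~\cite{BO,BJKM}. Two kinds of partial results are known.
\begin{enumerate}
\item {\em Large bodies.} Basu and Oertel~\cite{BO} proved~\eqref{eq:conj} when the projection of $K$ to $\R^n$ has very large lattice width. Cristi and Salas~\cite{CS} need only a ball of polynomial radius in the projection. Cheng and Basu~\cite{CB1} obtain the bound $1/(e2^n)$ from an $\ell_\infty$ ball of radius $3e(n+d)$.
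\item {\em Few fibers.} Cheng and Basu~\cite{CB2} proved~\eqref{eq:conj} for bodies with three fibers in $\Z\times\R^2$.
\end{enumerate}
For general bodies we know of no earlier improvement on~\eqref{eq:helly}.

\subsection*{Our Results}

In Section~\ref{sec:opt} we remove the dimension-dependent factor between the upper and lower bounds; see Theorem~\ref{thm:main} and Table~\ref{tab:bounds}. For a box of side $B$ and a volume tolerance $\delta$, the optimal number of oracle calls is $\Theta(2^n\log B)$ if $d=0$ and $\Theta(2^n\log(B^d/\delta))$ if $d\ge1$. The constants are absolute, and this holds as soon as $\log B$, respectively $\frac1d\log(B^d/\delta)$, is at least $n^2$. Corollary~\ref{cor:icomp} gives the corresponding result for constrained problems in the model of~\cite{BJKM}.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.7}
\begin{tabular}{cccc}
$S$ & {\bf Upper bound~\cite{BO}} & {\bf Theorem~\ref{thm:main}} & {\bf Lower bound~\cite{BO}}\\\hline
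$\Z^n$ & $O(n2^n\log B)$ & $O\big(2^n(\log B+n^2)\big)$ & $\Omega(2^n\log B)$\\
$\Z^n\times\R^d$ & $O\big(2^nd\log\frac{B^{n+d}}\delta\big)$ & $O\big(2^n(\log\frac{B^d}\delta+dn^2)\big)$ & $\Omega\big(2^n\log\frac{B^d}\delta\big)$
\end{tabular}
\caption{Oracle calls of cutting plane algorithms on a box of side $B$.}\label{tab:bounds}
\end{table}

In Section~\ref{sec:bounds} we turn to the conjecture. Theorem~\ref{thm:lower} shows that $\F(S,\mu_K)=\Omega(1/(n2^n))$ for every $K$ and every $d$. Theorem~\ref{thm:counter} disproves both forms of~\eqref{eq:conj} for all $n\ge88$ and all sufficiently large $d$.

Two questions remain open. We do not know whether the additive terms in Theorem~\ref{thm:main} can be reduced; for small boxes and coarse tolerances they leave a gap of up to a factor $O(n)$. We also do not know whether $\F(S,\mu_K)\ge c\,2^{-n}$ holds for some absolute constant $c>0$. Our bounds count oracle calls only, and we make no claim about running time.

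All constants in $O(\cdot)$, $\Omega(\cdot)$ and $\Theta(\cdot)$ are absolute, and $\log$ has base $2$. A {\em parity class} is a coset of $2\Z^n$ in $\Z^n$. We write $w_u(X):=\sup_{x\in X}u\cdot x-\inf_{x\in X}u\cdot x$. We use three classical facts about nonempty bounded convex sets $X,Y\subseteq\R^m$.
\begin{itemize}
\item {\em Brunn--Minkowski inequality}~\cite{Schneider}. We have $\vol(\frac{X+Y}2)^{1/m}\ge\frac12\vol(X)^{1/m}+\frac12\vol(Y)^{1/m}$.
\item {\em Gr\"unbaum's theorem}~\cite{Gr}. If $\vol(X)>0$, then every closed halfspace that contains the centroid of $X$ contains at least $1/e$ of its volume.
\item {\em Flatness theorem}~\cite{KL}. There is an absolute constant $c_0$, which we take to be a positive integer, such that $X\cap\Z^m\ne\emptyset$ whenever $X$ is open and $w_u(X)\ge c_0m^2$ for all $u\in\Z^m\setminus\{0\}$.
\end{itemize}

\section{Optimal bounds for optimization}\label{sec:opt}

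We work with the cutting plane algorithms of~\cite{BO}, described in terms of the interior $K$ of the search region.

\begin{definition}[CUTTING PLANE ALGORITHM]
The input is a tolerance $0<\delta<1$ and an open axis-parallel cube $K\subseteq\R^{n+d}$ of integer side $B\ge2$. In each iteration the algorithm queries a point $p\in K\cap S$, receives a subgradient $h$, and replaces $K$ by $\{p'\in K:h\cdot(p'-p)<0\}$. Once $\nu(K)\le\delta$, it returns the best point queried.
\end{definition}

Every point of the cube that is better than the returned point stays in $K$. In particular, for $d=0$ the answer is optimal within the cube. All we will use about an iteration is that it replaces $K$ by an open convex subset that misses $p$. We call any such replacement a {\em cut at $p$}.

\begin{theorem}\label{thm:main}
There is a deterministic rule for choosing the query points that reaches $\nu(K)\le\delta$, whichever cuts are returned, after
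\begin{align*}
&O\big(2^n\,(\log B+n\min\{n,\log B\})\big)&&\text{cuts if }d=0,\\
&O\big(2^n\,(\log(B^d/\delta)+dn\min\{n,\log B\})\big)&&\text{cuts if }d\ge1.
\end{align*}
\end{theorem}

The proof departs from the centerpoint algorithm in two ways. First, we measure progress by the sum of the $d$-th roots of the fiber volumes. These roots are concave, and this allows us to replace Helly's theorem by a count of midpoints. Second, we shrink $K$ along $k$-dimensional lattice subspaces for $k=n,n-1,\dots,0$ in turn. In stage $k$ the factor $2^n$ improves to $2^{n-k}$, so the costs of the stages form a convergent series.

\subsection{A midpoint lemma}

Two lattice points of the same parity have an integral midpoint. This observation underlies the theorem of Doignon, Bell and Scarf~\cite{Doignon,Bell,Scarf}, and we need a weighted form of it.

Let $\A$ be a finite nonempty set with weights $\omega:\A\to(0,\infty)$ and an equivalence relation $\sim$. Suppose that each pair $A\sim A'$ has a {\em midpoint} $m(A,A')=m(A',A)\in\A$, that each map $m(A,\cdot)$ is injective, and that
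\begin{equation}\label{eq:M1}
\omega(m(A,A'))\ge\tfrac12\max\{\omega(A),\omega(A')\}.
\end{equation}
We call new weights $\omega'$ {\em admissible} if $0\le\omega'\le\omega$ and, for all $A\sim A'$,
\begin{multline}\label{eq:M2}
\omega'(m(A,A'))\le\tfrac14\max\{\omega(A),\omega(A')\}\\
\Longrightarrow\quad \omega'(A)\le\tfrac12\omega(A)\ \text{ or }\ \omega'(A')\le\tfrac12\omega(A').
\end{multline}
We denote the totals of $\omega$ and $\omega'$ by $\Phi$ and $\Phi'$.

\begin{lemma}\label{lem:mid}
Suppose that $\sum_{A\sim A'}\omega(A)\omega(A')\ge\theta\Phi^2$ for some $\theta>0$, where the sum is over ordered pairs and includes $A=A'$. Then there are $M\in\A$ and an integer $1\le s\le16/\theta$ such that every admissible $\omega'$ with $\omega'(M)\le2^{-s}\omega(M)$ satisfies
$$\Phi'\le\Big(1-\frac{s\theta}{64}\Big)\Phi.$$
\end{lemma}

\begin{proof}
Let $A\sim A'$ have midpoint $M$. Define the {\em index} of the pair as the least integer $s$ with $2^{-s}\omega(M)\le\frac14\max\{\omega(A),\omega(A')\}$. By~\eqref{eq:M1} we have $s\ge1$, and by minimality $\max\{\omega(A),\omega(A')\}\le2^{3-s}\omega(M)$. Let $\Gamma(M,s)$ be the sum of $\min\{\omega(A),\omega(A')\}$ over the ordered pairs with midpoint $M$ and index $s$. Then
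$$\sum_{M\in\A}\sum_{s\ge1}2^{3-s}\omega(M)\,\Gamma(M,s)\ge\theta\Phi^2,
\qquad
\sum_{M\in\A}\sum_{s\ge1}2^{3-s}\omega(M)\,s=16\Phi.$$
Hence $\Gamma(M,s)\ge s\theta\Phi/16$ for some $M$ and $s$, which we now fix.

Among the pairs with midpoint $M$, an element of $\A$ occurs at most once in each position. So $\Gamma(M,s)\le\Phi$, and therefore $s\le16/\theta$. Now let $\omega'$ be as in the statement. By~\eqref{eq:M2}, in each pair counted by $\Gamma(M,s)$ some member loses at least half of its weight. Summing over these pairs gives $2(\Phi-\Phi')\ge\frac12\Gamma(M,s)$, which is the assertion.
\end{proof}

\subsection{Wide flats}

For the current set $K$, let $r(x):=\vol_d(K_x)^{1/d}$ if $d\ge1$, and let $r$ be the indicator function of $K$ if $d=0$. Then $0\le r\le B$. The function $r$ is positive exactly on the projection of $K$ to $\R^n$, and it is concave there by the Brunn--Minkowski inequality.

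Let $z\in\Z^n$ with $r(z)>0$. By Gr\"unbaum's theorem, a cut at the centroid of $\{z\}\times K_z$ multiplies the volume of this fiber by at most $1-1/e$. For $d=0$ it removes the fiber. Since $(1-1/e)^2<\frac12$,
\begin{equation}\label{eq:halve}
r(z)\text{ can be reduced by a factor of at least $2$ with at most $2(d+1)$ cuts.}
\end{equation}

A {\em $k$-flat} is a $k$-dimensional affine subspace $A\subseteq\R^n$ spanned by lattice points. An affine automorphism of $\Z^n$ takes $A$ to $\R^k\times\{0\}$, and takes the $k$-flats parallel to $A$ to the sets $\R^k\times\{z\}$ with $z\in\Z^{n-k}$. It follows that $A$ meets exactly $2^k$ parity classes, and that two parallel $k$-flats meet either the same classes or disjoint sets of classes. We use these coordinates to measure volume in $A$ and to apply the flatness theorem in $A$.

Let $1>\epsilon_0\ge\epsilon_1\ge\dots\ge\epsilon_n>0$ be thresholds, to be chosen later, and put
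$$P_k:=\{x\in\R^n:r(x)>\epsilon_k\},\qquad q_k:=2^{n-k+1}c_0(n+2)^3.$$
The sets $P_0\subseteq\dots\subseteq P_n$ are open and convex. The $q_k$ are even integers with $q_{k+1}=q_k/2$ and $\log q_0=O(n)$.

\begin{definition}
A $k$-flat $A$ is {\em wide} if $P_k\cap A\neq\emptyset$ and $w_u(P_k\cap A)\ge q_k$ for every $u\in\Z^n$ such that $u\cdot x$ is not constant on $A$. For a wide $k$-flat we set
$$G_A:=\{(x,t):x\in P_k\cap A,\ 0<t<r(x)\},\qquad \omega(A):=\vol_{k+1}(G_A)^{1/(k+1)}.$$
All other flats have weight $\omega(A):=0$.
\end{definition}

The wide $0$-flats are the lattice points of $P_0$, and their weights are given by $r$. The sets $G_A$ are convex. Cuts never create wide flats and never increase weights.

Let $A$ be a wide $k$-flat. Every translate of $P_k\cap A$ within $A$ contains a lattice point, by the flatness theorem. It contains at most $B^k$ of them, because some $k$ of the standard coordinates determine a point of $A$. Averaging over translates gives $1\le\vol_k(P_k\cap A)\le B^k$, and so
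\begin{equation}\label{eq:range}
\epsilon_k\le\omega(A)\le B.
\end{equation}

The first lemma shows that a single flat is cheap to shrink. As in Lenstra's algorithm~\cite{Lenstra} and in~\cite{BO,CS,CB1}, large width is used to round a central point to the lattice.

\begin{lemma}\label{lem:shrink}
The weight of a given wide $k$-flat can be reduced by a factor of at least $2$ with at most $10(d+1)(k+1)(k+3)$ cuts.
\end{lemma}

\begin{proof}
Let $A$ be the flat, let $X:=P_k\cap A$ and $G:=G_A$, and let $(x_0,t_0)$ be the centroid of $G$. Put $\lambda:=1/(k+2)$. Since $\lambda q_k\ge c_0k^2$, the set $(1-\lambda)x_0+\lambda X$ contains a lattice point $z=(1-\lambda)x_0+\lambda x_1$ with $x_1\in X$. (For $k=0$ this is trivial.) Choose $t_1$ with $(x_1,t_1)\in G$, and let $t:=(1-\lambda)t_0+\lambda t_1$.

The point $(z,t)$ is the centroid of $(1-\lambda)G+\lambda(x_1,t_1)$. This is a subset of $G$ of volume $(1-\lambda)^{k+1}\vol(G)\ge\vol(G)/e$. So every closed halfspace containing $(z,t)$ contains at least $e^{-2}$ of the volume of $G$. For the halfspace in which the last coordinate is at most $t$, this gives
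$$t\,\vol_k(X)\ge e^{-2}\vol_{k+1}(G)\ge e^{-2}\,\frac{r(z)\vol_k(X)}{k+1}.$$
The second inequality holds because the closure of $G$ contains the cone with base $X\times\{0\}$ and apex $(z,r(z))$. Thus $t\ge2^{-k-3}r(z)$.

By~\eqref{eq:halve}, at most $2(d+1)(k+3)$ cuts bring $r(z)$ down to $t$ or less. Afterwards either $A$ is no longer wide, or the new set $G_A$ is a convex subset of $G$ that misses $(z,t)$. In the second case its volume is at most $(1-e^{-2})\vol(G)$. As $(1-e^{-2})^5<\frac12$, it suffices to carry out this procedure at most $5(k+1)$ times.
\end{proof}

Wide $k$-flats in different parts of $K$ may have different directions. The next lemma shows that this cannot happen within a parity class, once the wide flats of higher dimension are gone.

\begin{lemma}\label{lem:parallel}
Suppose that there is no wide flat of dimension greater than $k$.
\begin{enumerate}[(i)]
\item If two wide $k$-flats $A,A'$ meet a common parity class, then they are parallel, and $\frac12(A+A')$ is a wide $k$-flat.
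\item There are at most $q_k^n$ wide $k$-flats.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The affine space $M:=\frac12(A+A')$ contains a lattice point, and its direction space is the sum of those of $A$ and $A'$. Hence it is a $j$-flat for some $j\ge k$. Let $X:=P_k\cap A$ and $X':=P_k\cap A'$. Then $P_j\cap M\supseteq\frac12(X+X')$, so
$$w_u(P_j\cap M)\ge\tfrac12w_u(X)+\tfrac12w_u(X').$$
If $u\in\Z^n$ is not constant on $M$, then it is not constant on at least one of $A$ and $A'$, and the right-hand side is at least $q_k/2$. For $j>k$ we have $q_k/2\ge q_j$, so $M$ would be wide, contrary to the hypothesis. Thus $j=k$ and the flats are parallel. In that case $u$ is constant on neither of them, and the right-hand side is at least $q_k$.

(ii) It suffices to show that distinct wide $k$-flats $A,A'$ cannot contain lattice points $a\in A$ and $a'\in A'$ that are congruent modulo $q_k$. Suppose they do. They are parallel by (i), so they span a $(k+1)$-flat $M$. Let $u\in\Z^n$ be nonconstant on $M$. If $u$ is nonconstant on $A$, then $w_u(P_k\cap A)\ge q_k$. Otherwise $u$ is constant on $A$ and on $A'$, and the two values differ by $u\cdot(a-a')$, which is a nonzero multiple of $q_k$. In both cases $w_u(P_{k+1}\cap M)\ge q_k$. So $M$ is wide, a contradiction.
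\end{proof}

\begin{lemma}\label{lem:stage}
Suppose that $k=0$, or that there is no wide flat of dimension greater than $k$. If there are at most $N$ wide $k$-flats, where $N\ge1$, then
$$O\Big((d+1)(k+1)^2\,2^{n-k}\log\frac{NB}{\epsilon_k}\Big)$$
cuts suffice to leave no wide $k$-flat.
\end{lemma}

\begin{proof}
The conclusion of Lemma~\ref{lem:parallel}(i) holds now and after any further cuts; for $k=0$ it is just the convexity of $P_0$. Let $\A$ be the set of wide $k$-flats, and suppose that it is not empty. Write $A\sim A'$ if $A$ and $A'$ meet a common parity class. Such flats are parallel, so they meet the same $2^k$ parity classes. Hence $\sim$ is an equivalence relation with at most $2^{n-k}$ equivalence classes. By the Cauchy--Schwarz inequality we may take $\theta=2^{k-n}$ in Lemma~\ref{lem:mid}.

Let $m(A,A'):=\frac12(A+A')\in\A$. Because equivalent flats are parallel, $m(A,\cdot)$ is injective. Concavity of $r$ gives $G_{m(A,A')}\supseteq\frac12(G_A+G_{A'})$, and the Brunn--Minkowski inequality yields
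\begin{equation}\label{eq:concave}
\omega(m(A,A'))\ge\tfrac12\omega(A)+\tfrac12\omega(A').
\end{equation}
This implies~\eqref{eq:M1}. We claim that the weights $\omega'$ after any further cuts are admissible. If $A$ or $A'$ is no longer wide, then the conclusion of~\eqref{eq:M2} holds. Otherwise~\eqref{eq:concave} holds for $\omega'$, and the premise of~\eqref{eq:M2} gives
$$\max\{\omega'(A),\omega'(A')\}\le2\omega'(m(A,A'))\le\tfrac12\max\{\omega(A),\omega(A')\}.$$
So the heavier of the two flats has lost half of its weight, as required.

We now proceed in rounds. In each round we take $M$ and $s$ from Lemma~\ref{lem:mid} for the current weights, and we apply Lemma~\ref{lem:shrink} to $M$ either $s$ times or until $M$ is no longer wide. This multiplies $\Phi$ by at most $e^{-s\theta/64}$. By~\eqref{eq:range}, we have $\Phi\le NB$ at the start, and $\Phi\ge\epsilon_k$ as long as a wide $k$-flat remains. The last round has $s\le16/\theta$. Therefore the values of $s$ over all rounds add up to at most $2^{n-k}\big(64\ln(NB/\epsilon_k)+16\big)$.
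\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\epsilon:=\delta^{1/d}$ if $d\ge1$, and $\epsilon:=\frac12$ if $d=0$.

Suppose first that $\log B\le n$. Take $\epsilon_0:=\epsilon/B^n$ and apply Lemma~\ref{lem:stage} once, with $k=0$ and $N=B^n$. This uses $O\big((d+1)2^n(n\log B+\log\frac1\epsilon)\big)$ cuts, which is within the stated bound. Afterwards $r\le\epsilon_0$ on $\Z^n$. So $\nu(K)=0$ if $d=0$, and $\nu(K)\le B^n\epsilon_0^d\le\delta$ if $d\ge1$.

Now suppose that $\log B>n$. Take
$$\epsilon_k:=\frac{\epsilon}{(n+1)\,q_0^n\,B^k}$$
and apply Lemma~\ref{lem:stage} for $k=n,n-1,\dots,0$, in this order. Each stage provides the hypothesis of the next, and Lemma~\ref{lem:parallel}(ii) allows $N=q_0^n$. The total number of cuts is
$$O\Big((d+1)2^n\sum_{k=0}^n\frac{(k+1)^2}{2^k}\big(n^2+(k+1)\log B+\log\tfrac1\epsilon\big)\Big).$$
This is $O\big((d+1)2^n(n^2+\log\frac B\epsilon)\big)$, as stated.

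At the end no flat is wide, so $P_0$ contains no lattice point. For $d=0$ this says that $\nu(K)=0$. For $d\ge1$, let $P_{n+1}$ be the projection of the initial cube to $\R^n$. We claim that
$$|P_{k+1}\cap\Z^n|\le q_0^nB^k\qquad(0\le k\le n).$$
This is clear for $k=n$. For $k<n$, consider the lattice points of $P_{k+1}$ in one residue class modulo $q_0$, and the flat that they span. An integer functional that is not constant on this flat varies by at least $q_0$ on these points. So the flat would be wide if its dimension exceeded $k$. Its dimension is therefore at most $k$, and the class contributes at most $B^k$ points. This proves the claim.

Every lattice point of $P_{n+1}$ lies in $P_{k+1}\setminus P_k$ for some $k$, and then its fiber has volume at most $\epsilon_k^d$. Hence $\nu(K)\le\sum_{k=0}^nq_0^nB^k\epsilon_k^d\le\delta$.
\end{proof}

\subsection{Constrained problems}

Basu, Jiang, Kerger and Molinaro~\cite{BJKM} consider~\eqref{eq:problem} with the additional constraint $(x,y)\in C$. Here $C\subseteq[-R,R]^{n+d}$ is closed and convex, and it is given by an oracle that strictly separates infeasible points. The fiber of $C$ through an optimal solution contains an $\ell_\infty$ ball of radius $\rho$, and $g$ is $L$-Lipschitz in the $\ell_\infty$ norm on each integer fiber of the box. The task is to find a feasible point whose value is within $\varepsilon$ of the optimum. Put
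$$\Lambda:=\log\frac{LR}{\min\{\rho,1\}\,\varepsilon}.$$
They prove a lower bound of $\Omega(2^nd\Lambda)$ queries for arbitrary deterministic algorithms. The best upper bound recorded there is $O(2^nd(n+d)\Lambda)$.

\begin{corollary}\label{cor:icomp}
Let $d\ge1$, $R\ge2$ and $0<\varepsilon\le L$. Then
$$O\big(2^nd\,(\Lambda+n\min\{n,\log R\})\big)$$
queries suffice. This matches the lower bound of~\cite{BJKM} up to an absolute constant whenever $\Lambda\ge n\min\{n,\log R\}$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with $\delta:=2^{-d\Lambda-1}$ to the cube of side $B:=\lceil2R\rceil+1$ centered at the origin. Then $\log(B^d/\delta)=O(d\Lambda)$. At a point outside $C$ we cut with a separating hyperplane, which needs no query if the point is outside $[-R,R]^{n+d}$. At a point of $C$ we cut with a subgradient. We return the best feasible point queried.

Let $p^\star$ be optimal, let $Y\subseteq C$ be the ball in its fiber, and put $\lambda:=\varepsilon/(2LR)$. All points of $(1-\lambda)p^\star+\lambda Y$ are feasible and have value at most $g(p^\star)+\varepsilon$. Their mixed-integer volume is $(2\lambda\rho)^d>\delta$, so one of them has been cut off. This can only have happened through a subgradient cut at a feasible point whose value is no larger.
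\end{proof}

\section{Bounds on $\F(S,\mu_K)$}\label{sec:bounds}

\subsection{A lower bound independent of the continuous dimension}

Lemma~\ref{lem:mid} also applies to the fiber volumes themselves, provided we only pair fibers of comparable volume. This restriction costs a factor $O(n)$.

\begin{theorem}\label{thm:lower}
Every bounded convex set $K\subseteq\R^{n+d}$ with $\nu(K)>0$ satisfies
$$\F(S,\mu_K)\ge\frac{1}{2^{n+10}(n+1)}.$$
\end{theorem}

\begin{proof}
By~\eqref{eq:helly} we may assume that $d\ge1$. Let $\omega(z):=\vol_d(K_z)$ and $\A:=\{z\in\Z^n:\omega(z)>0\}$, so that $\Phi=\nu(K)$. For $a,b$ of the same parity, the Brunn--Minkowski inequality gives
\begin{equation}\label{eq:logconcave}
\omega\big(\tfrac{a+b}2\big)\ge\sqrt{\omega(a)\omega(b)}.
\end{equation}
As in~\cite{CB2}, we will also apply this inequality to the part of $K$ that is left after removing some halfspaces.

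Consider a parity class that meets $\A$, and let $x$ be a heaviest point in it. Call a point $a\in\A$ of this class {\em light} if $\omega(a)\le4^{-n-1}\omega(x)$. For light $a$, inequality~\eqref{eq:logconcave} gives $\omega(\frac{a+x}2)\ge2^{n+1}\omega(a)$. Since $a\mapsto\frac{a+x}2$ is injective, the light points of the class weigh at most $2^{-n-1}\Phi$ in total. Divide the other points of $\A$ in the class into the groups
$$\{a:2^{-j-1}<\omega(a)/\omega(x)\le2^{-j}\},\qquad j=0,\dots,2n+1.$$

Over all parity classes we obtain at most $2^{n+1}(n+1)$ groups, of total weight at least $\Phi/2$. Take these groups, and each light point by itself, as the equivalence classes of $\sim$, and let $m(a,b):=\frac{a+b}2$. By the Cauchy--Schwarz inequality we may take $\theta=2^{-n-3}/(n+1)$. Equivalent points have weights within a factor of $2$, so~\eqref{eq:logconcave} implies~\eqref{eq:M1}. The fiber volumes $\omega'$ of any convex subset of $K$ are admissible. Indeed, they also satisfy~\eqref{eq:logconcave}, so the premise of~\eqref{eq:M2} gives
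$$\min\{\omega'(a),\omega'(b)\}\le\tfrac14\max\{\omega(a),\omega(b)\}\le\tfrac12\min\{\omega(a),\omega(b)\}.$$

Let $M$ and $s$ be given by Lemma~\ref{lem:mid}, and let $f>\F(S,\mu_K)$. Every point of $S$ lies in a closed halfspace $H$ with $\mu_K(H)\le f$. Starting from $K$, remove such a halfspace for the centroid of the remaining fiber over $M$. Do this $2s$ times, stopping early if that fiber has volume zero. By Gr\"unbaum's theorem, the convex set that remains has $\omega'(M)\le2^{-s}\omega(M)$. Therefore
$$\frac{s\theta}{64}\,\Phi\le\Phi-\Phi'\le2sf\,\Phi,$$
and so $f\ge\theta/128$.
\end{proof}

\subsection{A counterexample to Oertel's conjecture}

\begin{theorem}\label{thm:counter}
There are constants $\kappa<1$ and $d_0$ such that for all $n\ge88$ and $d\ge d_0$, some full-dimensional polytope $K\subseteq\R^{n+d}$ with $\nu(K)>0$ satisfies
$$\F(S,\mu_K)\le\frac{\kappa}{e\,2^n}.$$
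\end{theorem}

The conjectured worst case has a simplex of volume $1$ over each vertex of the unit cube. We replace the fiber over the origin by a smaller fiber together with $n$ light fibers just outside the cube. The light fibers are split into four groups, placed so that every point over the origin lies in a halfspace that avoids three of the groups. Since $\frac14<\frac1e$, this allows the total volume to exceed $2^n$.

\begin{proof}
First let $n=88$ and $d=3+D$, and write points as $(x,v,y)\in\R^n\times\R^3\times\R^D$. On $\R^3$ define $\ell_i(v):=v_i$ for $i=1,2,3$ and $\ell_4(v):=-v_1-v_2-v_3$. Let
\begin{align*}
T&:=\{v:\ell_j(v)\ge-1\text{ for all }j\},\\
Q_i&:=\{v:-1\le\ell_j(v)\le0\text{ for all }j\ne i\}\qquad(i=1,\dots,4).
\end{align*}
The four forms sum to zero, so $Q_i\subseteq T$ and $\ell_i\le3$ on $T$. Any three of them form a coordinate system of determinant $\pm1$. Hence
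$$\vol(Q_i)=1,\qquad\vol(T)=\frac{4^3}{6}=\frac{32}3,\qquad\vol(T\cap\{\ell_i\ge0\})=\frac{3^3}6=\frac92.$$
Let $\Delta\subseteq\R^D$ be a simplex of volume $1$ with centroid $0$, and put
$$\eta:=256^{-1/D},\qquad\sigma:=\frac{1+\eta}2,\qquad\gamma:=\Big(\frac D{D+1}\Big)^D.$$
Then $\sigma^D\ge\eta^{D/2}=\frac1{16}$ and $\gamma>\frac1e$. As $D\to\infty$, we have $\sigma^D\to\frac1{16}$ and $\gamma\to\frac1e$.

Partition $\{1,\dots,88\}$ into sets $I_1,\dots,I_4$ of size $22$. For each nonzero $z\in\{0,1\}^n$, choose an index $i(z)$ such that $z_j=1$ for some $j\in I_{i(z)}$. Let $Z:=\{0,1\}^n\cup\{-\mathbf e_1,\dots,-\mathbf e_n\}$, where the $\mathbf e_j$ are the unit vectors. Define
$$F_z:=\begin{cases}
Q_{i(z)}\times\Delta&\text{if }z\in\{0,1\}^n\setminus\{0\},\\
T\times\sigma\Delta&\text{if }z=0,\\
Q_i\times\eta\Delta&\text{if }z=-\mathbf e_j\text{ with }j\in I_i,
\end{cases}$$
and let $K$ be the convex hull of the sets $\{z\}\times F_z$, $z\in Z$.

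\begin{claim}\label{claim:fibers}
We have $K_z=F_z$ for $z\in Z$, and $K_z=\emptyset$ for all other $z\in\Z^n$.
\end{claim}

\begin{proof}\renewcommand{\qedsymbol}{$\diamond$}
The polytope $\conv Z$ lies in $[-1,1]^n$, and its only point with $x_j=-1$ is $-\mathbf e_j$. So its lattice points are exactly those of $Z$, and each $-\mathbf e_j$ is a vertex. Its face $\{x_j=1\}$ is a facet of the unit cube, so every nonzero point of $\{0,1\}^n$ is a vertex as well. This proves the claim for all $z\ne0$.

Now write a point $(0,v,y)\in K$ as a convex combination of points of the sets $\{z\}\times F_z$. Clearly $v\in T$. Let $\lambda_+,\lambda_0,\lambda_-$ be the total coefficients of the three cases in the definition of $F_z$, in that order. Summing the $x$-coordinates gives $\lambda_+\le\lambda_-$. Hence $\lambda_++\eta\lambda_-\le\sigma(\lambda_++\lambda_-)$, and so
$$y\in(\lambda_++\sigma\lambda_0+\eta\lambda_-)\Delta\subseteq\sigma\Delta.$$
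Thus $(v,y)\in F_0$.
\end{proof}

It follows that
\begin{equation}\label{eq:total}
\nu(K)=2^n-1+\frac{32}3\,\sigma^D+\frac{88}{256}\ge2^n+\frac1{96}.
\end{equation}

\begin{claim}\label{claim:depth}
If $D$ is large enough, then every point $(z,\bar v,\bar y)\in S$ lies in a closed halfspace $H$ with $\nu(K\cap H)\le\gamma$.
\end{claim}

\begin{proof}\renewcommand{\qedsymbol}{$\diamond$}
If $z\notin Z$, then the point can be strictly separated from $K$.

Let $z\in Z\setminus\{0\}$. Some barycentric coordinate of $\bar y$ with respect to $\Delta$ is at least $1/(D+1)$. This condition defines a halfspace $\{y:u\cdot y\ge0\}$ that contains $\bar y$ and exactly the fraction $\gamma$ of each of $\Delta$ and $\eta\Delta$. Since $z$ is a vertex of $\conv Z$, there is a vector $a$ with $a\cdot(z'-z)<0$ for all $z'\in Z\setminus\{z\}$. After scaling $a$ up, the halfspace
$$H:=\{(x,v,y):u\cdot y+a\cdot(x-z)\ge0\}$$
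meets no integer fiber of $K$ other than the one over $z$. So $\nu(K\cap H)\le\gamma$.

Finally let $z=0$. Choose $i$ with $\ell_i(\bar v)\ge0$, and let
$$H:=\Big\{(x,v,y):\ell_i(v)\ge4\sum_{j\in I_i}x_j\Big\}.$$
This halfspace contains the given point. Because $\ell_i\le3$ on $T$, it misses the fiber over every $z'\in Z$ that has $z'_j=1$ for some $j\in I_i$. Next let $z'\in Z\setminus\{0\}$ vanish on $I_i$. The first factor of $F_{z'}$ is then $Q_{i'}$ for some $i'\ne i$, and $\ell_i\le0$ on $Q_{i'}$. So $H$ meets this fiber in a set of volume zero. Only the fibers over $0$ and over $-\mathbf e_j$ with $j\in I_i$ remain, and thus
$$\nu(K\cap H)\le\frac92\,\sigma^D+\frac{22}{256}.$$
As $D\to\infty$, the right-hand side tends to $\frac{47}{128}=0.3671\ldots$, which is less than $\frac1e=0.3678\ldots$. So it is less than $\gamma$ for large $D$.
\end{proof}

By~\eqref{eq:total} and Claim~\ref{claim:depth}, for all large $D$ we have
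$$e\,2^n\,\F(S,\mu_K)\le\frac{e\gamma}{1+2^{-88}/96}.$$
Since $e\gamma\to1$, this proves the theorem for $n=88$, with any $\kappa$ strictly between $(1+2^{-88}/96)^{-1}$ and $1$.

For $n>88$ take $[0,1]^{n-88}\times K$. This multiplies the mixed-integer volume by $2^{n-88}$. Claim~\ref{claim:depth} remains true: each copy of $K$ lies over a vertex of $[0,1]^{n-88}$, so a halfspace chosen for one copy can be tilted to miss all the others. The same $\kappa$ and $d_0$ therefore work for every $n\ge88$.
\end{proof}

\begin{remark}
The construction gives a value of $\kappa$ very close to $1$ and a very large $d_0$. It does not decide~\eqref{eq:conj} for small $n$, and in particular not for $n=1$.
\end{remark}

\end{document}
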